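\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\pl}[1]{(-\Delta)^s_{p,#1}}

\title[Full range regularity for the fractional $p$-Laplacian]{Higher differentiability for the fractional $p$-Laplacian in the full range, and optimal regularity for large $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
Let $p\ge2$. Schikorra showed that solutions of the fractional $p$-Laplace equation of order $s$ gain $\eps$ derivatives when the data gain $\eps(p-1)$ derivatives, provided $\eps$ is small. We prove this for every $\eps\in(0,1-s)$. The main step is a Lipschitz estimate which also holds for $sp\le p-2$, where the previous theory stops at the exponent $sp/(p-2)$. In that range we find the optimal interior regularity of fractional $p$-harmonic functions: they are H\"older smooth of order $p-1$ and in general no better, unless $p$ is an even integer, in which case they are $C^\infty$. Together with a theorem of Giovagnoli, Jesus and Silvestre, this gives $C^{1,\alpha}$ regularity for all $s\in(0,1)$ and $p\ge 2$.
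\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge1$, $s\in(0,1)$ and $p\in[2,\infty)$, and write $J(t)=|t|^{p-2}t$ and $K(z)=|z|^{-n-sp}$. For open sets $\Omega\subset D\subset\R^n$ and $\varphi\in C_c^\infty(\Omega)$ we set
\[
 \pl{D}u[\varphi]:=\frac12\int_D\int_D J(u(x)-u(y))\,(\varphi(x)-\varphi(y))\,K(x-y)\,dx\,dy .
\]
The choice $D=\R^n$ gives the usual fractional $p$-Laplacian. The choice $D=\Omega$ gives, up to the factor $\frac12$, the regional operator studied in \cite{Sch}. We call $u:D\to\R$ a \emph{solution} of $\pl{D}u=f$ in $\Omega$ if $u\in W^{s,p}_{loc}(\Omega)$, $\int_D|u|^{p-1}(1+|y|)^{-n-sp}dy<\infty$, and $\pl{D}u[\varphi]=f[\varphi]$ for all $\varphi\in C_c^\infty(\Omega)$.

For a ball $B=B_R(x_0)\subset D$, an integer $k\ge0$ and $c\in\R$, put
\[
 E_k(u,c;B):=\Big(\fint_B|u-c|^p\Big)^{\frac1p}+\Big(R^{sp+k}\int_{D\setminus B}\frac{|u(y)-c|^{p-1}}{|y-x_0|^{n+sp+k}}\,dy\Big)^{\frac1{p-1}},
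\]
and $E_k(u;B):=\min_c E_k(u,c;B)$. Then $E_0$ is the familiar nonlocal excess, and $E_{k+1}\le E_k$.

Using a nonlinear commutator estimate, Schikorra \cite[Theorem 1.3]{Sch} found an $\eps_0>0$ such that solutions $u\in W^{s,p}(\Omega)$ of $\pl{\Omega}u=f$ satisfy
\begin{equation}\label{eq:sch}
 f\in\big(W_0^{s-\eps(p-1),p}(\Omega)\big)^\ast\quad\Longrightarrow\quad u\in W^{s+\eps,p}_{loc}(\Omega)
\end{equation}
for $0<\eps<\eps_0$. The smallness of $\eps$ is needed there to absorb the commutator. Related self-improving results, which allow rough kernels, are due to Kuusi, Mingione and Sire \cite{KMS1} and to Lee and Song \cite{LS}. Our first theorem removes the smallness assumption for the kernel $K$. It covers all $\eps$ for which $W^{s+\eps,p}$ is defined by a Gagliardo seminorm.

\begin{theorem}\label{th:diff}
Let $\eps\in(0,1-s)$ and $q\in[p,\infty]$, and put $\tau=\eps(p-1)-s$ and $\ell=\frac q{p-1}$. Let $f$ belong to the Besov space $B^\tau_{\ell,\ell}(\R^n)$, and let $u$ be a solution of $\pl{D}u=f$ in $\Omega$. Then $u\in W^{s+\eps,q}_{loc}(\Omega)$, and for every ball $B$ with $16B\Subset\Omega$,
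\[
 [u]_{W^{s+\eps,q}(B)}\le C\Big(E_0(u;16B)+\|f\|_{B^\tau_{\ell,\ell}(\R^n)}^{\frac1{p-1}}\Big).
\]
The constant depends only on $n,s,p,q,\eps$ and the radius of $B$.
\end{theorem}

Here $W^{\sigma,\infty}=C^{0,\sigma}$. If $q=p$ and $\tau<0$, then $B^\tau_{\ell,\ell}(\R^n)$ is the dual of $W^{s-\eps(p-1),p}(\R^n)$, so by the Hahn--Banach theorem our hypothesis is that of \eqref{eq:sch}. For larger $\eps$ the Besov scale continues this hypothesis to $\tau\ge0$. If $D=\Omega$, then $E_0(u;16B)\le C[u]_{W^{s,p}(\Omega)}$ by H\"older's inequality, and we obtain the form of the estimate in \cite{Sch}.

Parts of this range have been reached before, for $D=\R^n$. After the work of Brasco and Lindgren \cite{BL} and of Brasco, Lindgren and Schikorra \cite{BLS}, Diening and Nowak \cite{DN} proved Calder\'on--Zygmund estimates for data in Lebesgue spaces and orders of differentiability below $\min\{1,\frac{sp}{p-1}\}$. The closest result is due to Diening, Kim, Lee and Nowak \cite{DKLN}. For $f\in W^{\tau,p'}_{loc}$ with $0<\tau<\min\{1,\frac{sp}{p-2}\}$ and $\frac{\tau+sp}{p-1}\le1$, they obtain $u\in W^{\sigma,p}_{loc}$ for all $\sigma<\frac{\tau+sp}{p-1}$. In our notation $\frac{\tau+sp}{p-1}=s+\eps$. Thus Theorem~\ref{th:diff} attains the endpoint whenever it is less than one, and it has no upper restriction on $\tau$ other than $s+\eps<1$.

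The restriction on $\tau$ in \cite{DKLN} reflects what was known for $f=0$. If $sp>p-2$, fractional $p$-harmonic functions are locally Lipschitz, by Biswas and Topp \cite{BT} and Biswas and Sen \cite{BS}. They are even $C^{1,\alpha}$, by Giovagnoli, Jesus and Silvestre \cite{GJS}; see also \cite{GJ} for nonzero data and \cite{Zh} for $p<2$. If $sp\le p-2$, the H\"older and Sobolev estimates of B\"ogelein, Duzaar, Liao, Molica Bisci and Servadei \cite{BDLMS}, and those of \cite{DKLN,BS}, do not go beyond the exponent $\frac{sp}{p-2}\le1$. We know of no earlier result that does, and the introduction of \cite{GJS} records the expectation that solutions need not be Lipschitz when $sp<p-2$. In fact they are much more regular.

For $\gamma=m+\alpha$ with an integer $m\ge0$ and $\alpha\in(0,1]$, we write $\Lip_\gamma:=C^{m,\alpha}$ and $[u]_{\Lip_\gamma}:=[\nabla^mu]_{C^{0,\alpha}}$. In particular $\Lip_1$ is the Lipschitz class.

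\begin{theorem}\label{th:reg}
Let $sp\le p-2$, and let $u$ be a solution of $\pl{D}u=0$ in $B_R$. Then
\[
 R^{\gamma}[u]_{\Lip_\gamma(B_{R/2})}\le C(n,s,p,\gamma)\,E_0(u;B_R)\qquad\text{for }1\le\gamma\le p-1 .
\]
If $p$ is an even integer, this holds for every $\gamma\ge1$.
\end{theorem}

The exponent $p-1$ is optimal.

\begin{theorem}\label{th:sharp}
Let $sp\le p-2$, and suppose that $p$ is not an even integer. There are a bounded solution of $\pl{\R^n}u=0$ in $B_1$ and a point $x_0\in B_1$ such that, for every $\gamma>p-1$, $u$ is not of class $\Lip_\gamma$ in any neighborhood of $x_0$.
\end{theorem}

The range of Theorem~\ref{th:reg} is the complement, within $p\ge2$, of the range $2\le p<\frac2{1-s}$ of \cite[Theorem 1.1]{GJS}. The two theorems together settle the $C^{1,\alpha}$ problem in the superquadratic case.

\begin{corollary}
For all $s\in(0,1)$ and $p\ge2$ there is $\alpha=\alpha(n,s,p)>0$ such that every solution of $\pl{\R^n}u=0$ in $\Omega$ belongs to $C^{1,\alpha}_{loc}(\Omega)$.
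\end{corollary}

Let us explain the mechanism. The derivatives of a solution satisfy a linear equation with kernel $|u(x)-u(y)|^{p-2}K(x-y)$. If $u$ is Lipschitz and $sp\le p-2$, this operator has no positive order, and one cannot expect smoothing from short-range interactions. However, the long-range interactions contribute a zero-order term whose coefficient is strictly positive unless $u$ is constant. The equation then behaves like an implicit equation $F(x,u(x))=0$ with $\partial_tF>0$, where $F$ is as smooth as $J$.

To make this quantitative we must rescale, and the tail in $E_0$ decays too slowly for that. We therefore prove the following statement, which contains Theorem~\ref{th:reg} and is also the basis of Theorem~\ref{th:diff}.

\begin{theorem}\label{th:poly}
Assume one of the following:
\begin{enumerate}
\item[(i)] $sp<p-1$ and $\gamma=1$;
\item[(ii)] $sp\le p-2$ and $\gamma>1$, where $\gamma\le p-1$ unless $p$ is an even integer.
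\end{enumerate}
Let $k\ge0$, let $P$ be a polynomial of degree less than $k$ (so $P=0$ if $k=0$), and let $u$ be a solution of $\pl{D}u=P$ in $B_R$. Then
\[
 R^\gamma[u]_{\Lip_\gamma(B_{R/2})}\le C(n,s,p,k,\gamma)\,E_k(u;B_R).
\]
\end{theorem}

Note that $P$ does not appear on the right-hand side. We do not treat $p<2$ or rough kernels, and we do not determine the optimal exponent when $sp>p-2$.

\section{Outline and notation}

In Section~\ref{s:split} we split the operator into a short-range and a long-range part and derive preliminary bounds. Section~\ref{s:lip} contains the Lipschitz estimate, and Section~\ref{s:diff} deduces Theorem~\ref{th:diff} from it. We prove the higher regularity in Section~\ref{s:high} and its optimality in Section~\ref{s:sharp}. The appendix collects standard tools and the results we quote.

Several ingredients have predecessors. Difference quotients for this equation go back to \cite{BL}, and the far field is treated as a right-hand side in \cite{DKLN,BDLMS}. The tail with $k=1$ occurs in \cite{GJS}. Discarding polynomials in exchange for faster decay of the kernel is an idea of Dipierro, Savin and Valdinoci \cite{DSV} from the linear theory. The comparison scheme of Section~\ref{s:diff} follows \cite{KMS2,DN}, and Lemma~\ref{la:boot} uses a finite difference version of Bony's paralinearization \cite{Bo}.

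Constants $c,C>0$ depend on $n,s,p,k$ and on the parameters of the statement at hand. They never depend on $D$, $u$ or $P$. We write $B_r=B_r(0)$, denote by $\lambda B$ the concentric dilate of a ball $B$, and set
\[
 \omega(u;B):=\min_{c\in\R}\Big(\fint_B|u-c|^p\Big)^{\frac1p},\qquad \kappa:=\frac{sp+k}{p-1}.
\]
If $u$ is a solution with a polynomial right-hand side, so is $(u(x_0+\lambda\,\cdot)-c)/\mathcal N$, for a rescaled $D$ and a polynomial of the same degree. The quantities $\omega$ and $E_k$ on corresponding balls are divided by $\mathcal N$. We often use that
\begin{equation}\label{eq:J}
 c(|a|+|b|)^{p-2}\le\frac{J(a)-J(b)}{a-b}\le C(|a|+|b|)^{p-2}\qquad(a\ne b).
\end{equation}
The function $J$ is locally of class $\Lip_{p-1}$, and it is a polynomial if $p$ is an even integer.

\section{Splitting the operator: Preliminary bounds}\label{s:split}

Fix $k\ge0$. We call $u$ \emph{normalized} if it is a solution of $\pl{D}u=P$ in $B_{16}$ with $\deg P<k$ and $E_k(u,0;B_{16})\le1$. For such $u$ we put
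\[
 \mu=\mu(u):=1+\int_{D\setminus B_{16}}|u(y)|^{p-2}K(y)\,dy .
\]
This number is finite by H\"older's inequality, and $\mu\le C$ if $k=0$. For $k\geq 1$ it can be arbitrarily large, and \emph{all constants below are independent of $\mu$}.

Fix a radial $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. For $0<r\le1$ let $K_r(z)=\chi(z/r)K(z)$ and $K^r=K-K_r$, and define
\begin{align*}
 N_ru[\varphi]&:=\frac12\iint J(u(x)-u(y))(\varphi(x)-\varphi(y))K_r(x-y)\,dx\,dy,\\
 F_r(x,t)&:=\int_DJ(t-u(y))K^r(x-y)\,dy-P(x),\qquad x\in B_{14},\ t\in\R .
\end{align*}
The function $F_r$ is $C^1$ and increasing in $t$. By density, the equation gives
\begin{equation}\label{eq:split}
 N_ru[\varphi]+\int F_r(x,u(x))\varphi(x)\,dx=0
\end{equation}
for all $\varphi\in W^{s,p}(\R^n)$ with compact support in $B_{14}$. For $x\in B_{14}$ we have
\begin{equation}\label{eq:kernel}
 |\nabla_x^jK^r(x-y)|\le C_j\,\big(r(1+|y|)\big)^{-n-sp-j},
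\end{equation}
and $K^r(x-y)$ is comparable to $K(y)$ if $|y|\ge16$. Moreover,
\begin{equation}\label{eq:mu}
 \int_D(1+|u|^{p-2})(1+|y|)^{-n-sp}\,dy\le C\mu .
\end{equation}

\begin{lemma}\label{la:F}
Let $u$ be normalized.
\begin{enumerate}
\item[(a)] Let $L>0$ and $\gamma\ge1$, with $\gamma\le p-1$ unless $p$ is an even integer. There are $C$ and $A$ such that $\|F_r\|_{\Lip_\gamma(B_{14}\times(-L,L))}\le C\mu r^{-A}$ for $0<r\le1$.
\item[(b)] There is a constant $M$ such that $|u|\le M$ in $B_{13}$ and $\pm F_1(\cdot,\pm M)>0$ in $B_{14}$.
\item[(c)] There is a constant $\mu_1$ such that, if $\mu\ge\mu_1$, then $\partial_tF_r(x,t)\ge c\mu$ for $x\in B_{14}$, $|t|\le M+1$ and $0<r\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We first show that
\begin{equation}\label{eq:F0}
 |\nabla^j_xF_1(x,0)|\le C_j\mu\qquad(x\in B_{14},\ j\ge0).
\end{equation}
For $j\ge k$ we have $\nabla^jP=0$, so \eqref{eq:kernel} and the normalization give the better bound $C_j$. Hence $F_1(\cdot,0)$ differs from a polynomial of degree less than $k$ by a function that is bounded in $C^k(B_{14})$. All norms on such polynomials are equivalent, so
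\[
 \mathcal A:=\|F_1(\cdot,0)\|_{C^k(B_{14})}\le C+C\sup_\varphi\Big|\int F_1(x,0)\varphi\,dx\Big|,
\]
where $\varphi\in C_c^\infty(B_1)$ and $\|\varphi\|_{C^1}\le1$. By \eqref{eq:J} and \eqref{eq:mu}, $|F_1(x,t)-F_1(x,0)|\le C(\mu|t|+|t|^{p-1})$. Thus \eqref{eq:split} and H\"older's inequality give
\[
 \mathcal A\le C\mu+C\mathcal I^{\frac{p-1}p},\qquad \mathcal I:=\int_{B_2}\int_{B_2}|u(x)-u(y)|^pK_1(x-y)\,dx\,dy .
\]
Now test \eqref{eq:split} with $\eta^pu$, where $\eta\in C_c^\infty(B_3)$, $0\le\eta\le1$, and $\eta=1$ on $B_2$. By Young's inequality, $J(u(x)-u(y))(\eta^pu(x)-\eta^pu(y))$ is at least
\[
 \tfrac12\max\{\eta(x),\eta(y)\}^p|u(x)-u(y)|^p-C(|u(x)|^p+|u(y)|^p)|\eta(x)-\eta(y)|^p .
\]
Since $F_1(x,t)t\ge F_1(x,0)t$, we obtain $\mathcal I\le C+C\mathcal A$. Therefore $\mathcal A\le C\mu$, which proves \eqref{eq:F0}.

The difference $F_r(x,0)-F_1(x,0)$ involves only the values of $u$ in $B_{15}$, so its $j$-th derivatives are at most $Cr^{-n-sp-j}$. Finally,
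\[
 F_r(x,t)-F_r(x,0)=\int_D\big(J(t-u(y))-J(-u(y))\big)K^r(x-y)\,dy .
\]
As a function of $t\in(-L,L)$, the first factor has $\Lip_\gamma$ norm at most $C(1+|u(y)|^{p-2})$. Now (a) follows from \eqref{eq:kernel} and \eqref{eq:mu}.

(b) For $t\ge0$, \eqref{eq:J} gives $J(t-a)-J(-a)\ge ct(|a|^{p-2}+t^{p-2})$. With \eqref{eq:F0} we get $F_1(x,t)\ge-C\mu+ct(\mu-1)+ct^{p-1}$. So there is a constant $M_0$ such that
\begin{equation}\label{eq:sign}
 F_1(x,t)\ge ct^{p-1}\qquad\text{for }t\ge M_0 .
\end{equation}
Fix $\zeta\in C_c^\infty(B_{16})$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{15}$, and let $v=(\zeta u-M_0)_+\in W^{s,p}(\R^n)$. For $0\le\varphi\in C_c^\infty(B_{14})$, test \eqref{eq:split} with $\varphi\min\{1,j(u-M_0)_+\}$ and let $j\to\infty$. The integrand of $N_1$ is bounded below by the integrable function $-|u(x)-u(y)|^{p-1}|\varphi(x)-\varphi(y)|K_1(x-y)$. Its limit is at least $J(v(x)-v(y))(\varphi(x)-\varphi(y))K_1(x-y)$, as one sees by distinguishing whether $u(x)$ and $u(y)$ exceed $M_0$. Fatou's lemma and \eqref{eq:sign} yield
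\[
 N_1v[\varphi]\le-c\int v^{p-1}\varphi .
\]
On the other hand, $\int J(v(x)-v(y))K^1(x-y)\,dy\le Cv(x)^{p-1}$. Hence, for a small constant $c'>0$, $v$ is a subsolution in $B_{14}$ for the kernel $K_1+c'K^1$, which is comparable to $K$. Theorem~\ref{th:known}(a) bounds $v$ in $B_{13}$. The same argument applies to $-u$, and we take $M\ge M_0$ large enough.

(c) We have
\[
 \partial_tF_r(x,t)=(p-1)\int_D|t-u(y)|^{p-2}K^r(x-y)\,dy .
\]
The part of the integral over $D\setminus B_{16}$ is at least $c(\mu-1)-C|t|^{p-2}$.
\end{proof}

\begin{lemma}\label{la:holder}
Let $u$ be normalized, and assume that $k=0$ or $sp<p-1$. Then $[u]_{C^{0,\gamma}(B_{10})}\le C$ for every $0<\gamma<\min\{1,\frac{sp}{p-1}\}$.
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{eq:bddF}
 |F_1(x,u(x))|\le C\qquad\text{in }B_{11}.
\end{equation}
If $\mu$ is bounded by a constant, in particular if $k=0$, this follows from Lemma~\ref{la:F}. So let $sp<p-1$ and let $\mu$ be large. By Lemma~\ref{la:F} there is a function $\psi:B_{14}\to[-M,M]$ with $F_1(x,\psi(x))=0$. Since $\partial_tF_1\ge c\mu$ and $|\nabla_xF_1|\le C\mu$, its Lipschitz constant is at most $C$. Put
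\[
 \Psi(x)=\psi(x)+2M\min\{1,(|x|-11)_+\}+\Lambda/\mu .
\]
Because $sp<p-1$, we have $\int|\Psi(x)-\Psi(y)|^{p-1}K_1(x-y)\,dy\le C_1$ for $x\in B_{13}$, with $C_1$ independent of $\Lambda$. By Lemma~\ref{la:F}(c) we can fix a constant $\Lambda$ such that $F_1(x,\psi(x)+\Lambda/\mu)\ge C_1+1$ whenever $\mu\ge\max\{\mu_1,\Lambda\}$.

Let $\varphi=(u-\Psi)_+$ in $B_{13}$ and $\varphi=0$ elsewhere. Then $\varphi$ vanishes outside $B_{12}$. Since $J$ is increasing, $N_1u[\varphi]\ge N_1\Psi[\varphi]\ge-C_1\int\varphi$. Also $F_1(x,u)\ge C_1+1$ where $\varphi>0$. So \eqref{eq:split} forces $\varphi=0$. Together with the symmetric argument, this gives $|u-\psi|\le\Lambda/\mu$ in $B_{11}$. Now \eqref{eq:bddF} follows from Lemma~\ref{la:F}(a).

With $\zeta$ as above, the function $\zeta u\in W^{s,p}(\R^n)$ satisfies
\[
 \pl{\R^n}(\zeta u)=-F_1(x,u(x))+\int J\big(u(x)-\zeta(y)u(y)\big)K^1(x-y)\,dy
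\]
in $B_{11}$. The right-hand side is bounded, and Theorem~\ref{th:known}(b) applies.
\end{proof}

\section{The Lipschitz estimate: Proof of Theorem~\ref{th:poly}(i)}\label{s:lip}

A stopping time argument reduces both parts of Theorem~\ref{th:poly} to solutions that are quantitatively nonconstant. Since $E_k$ decreases in $k$, it suffices to prove the theorem for large $k$.

\begin{lemma}\label{la:stop}
Let $\gamma\ge1$, and let $k$ be so large that $\kappa>\gamma$. Suppose that for every $\delta>0$ there are $\rho_\delta\in(0,1]$ and $C_\delta$ such that
\begin{equation}\label{eq:H}
 u\text{ normalized},\quad\omega(u;B_1)\ge\delta\quad\Longrightarrow\quad[u]_{\Lip_\gamma(B_{\rho_\delta})}\le C_\delta .
\end{equation}
Then the estimate of Theorem~\ref{th:poly} holds for these $\gamma$ and $k$.
\end{lemma}

\begin{proof}
For $x_0\in B_{R/2}$ we have $E_k(u;B_{R/2}(x_0))\le CE_k(u;B_R)$. We rescale $B_{R/2}(x_0)$ to $B_{16}$. By Lemma~\ref{la:camp}(a), it then suffices to show that every normalized $u$ satisfies
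\begin{equation}\label{eq:camp}
 \inf_{\deg T<\gamma}\Big(\fint_{B_\rho}|u-T|^p\Big)^{\frac1p}\le C\rho^\gamma\qquad(0<\rho\le16),
\end{equation}
where $T$ ranges over polynomials.

If $\omega(u;B_r)\le r^\gamma$ for all $r=2^{-j}$, $j\ge0$, then \eqref{eq:camp} holds with constant polynomials. Otherwise let $r$ be the largest such radius with $\omega(u;B_r)>r^\gamma$. Then
\begin{equation}\label{eq:above}
 \omega(u;B_\rho)\le C\rho^\gamma\qquad(r\le\rho\le16).
\end{equation}
Since $\kappa>\gamma$, Lemma~\ref{la:tail} gives $E_k(u;B_{16r})\le C_1r^\gamma$. For a suitable $c$, the function $\tilde u=(u(r\,\cdot)-c)/(C_1r^\gamma)$ is therefore normalized, and $\omega(\tilde u;B_1)\ge\delta:=1/C_1$. By \eqref{eq:H} we get $[u]_{\Lip_\gamma(B_{\rho_\delta r})}\le C_1C_\delta$. This proves \eqref{eq:camp} for $\rho\le\rho_\delta r$, by Taylor's formula. For $\rho\ge\rho_\delta r$ it follows from \eqref{eq:above}.
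\end{proof}

The next lemma is a local maximum principle in which all the coercivity comes from the zero-order term.

\begin{lemma}\label{la:max}
Let $0<\rho_0<\rho_1\le10$, $r_0\in(0,1]$, $c_0,C_0,\vartheta,A>0$, $\mu\ge1$ and $\lambda>0$. Let $a$ be measurable and symmetric on $B_{\rho_1}\times B_{\rho_1}$, with
\[
 0\le a(x,y)K(x-y)\le C_0|x-y|^{\vartheta-1-n}\qquad\text{for }|x-y|\le1 .
\]
Let $w\in C(\overline{B_{\rho_1}})\cap W^{s,p}(B_{\rho_1})$. Suppose that for each $r\in(0,r_0]$ there are bounded functions $b_r\ge c_0\mu$ and $g_r$, with $|g_r|\le\mu r^{-A}\lambda$, such that
\[
 \frac12\iint a(x,y)(w(x)-w(y))(\varphi(x)-\varphi(y))K_r(x-y)\,dx\,dy+\int b_rw\varphi=\int g_r\varphi
\]
for all bounded $\varphi\in W^{s,p}(\R^n)$ with compact support in $B_{\rho_1-r}$, the integrals being absolutely convergent. Then $|w|\le C\lambda$ in $B_{\rho_0}$, with $C$ independent of $\mu$, $\lambda$ and $w$.
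\end{lemma}

\begin{proof}
Write $S(\rho)=\sup_{B_\rho}|w|$. Let $\rho_0\le\rho<\rho'\le\rho_1$, $d=\rho'-\rho$ and $r\le\min\{r_0,d/4\}$. For $\beta>0$ put
\[
 \Psi(x)=S(\rho')\min\{1,2(|x|-\rho)_+/d\}+\beta .
\]
Let $\varphi=(w-\Psi)_+$ in $B_{\rho'}$ and $\varphi=0$ elsewhere. Then $\varphi$ vanishes outside $B_{\rho+d/2}$. The pairs $(x,y)$ that contribute to the double integral lie in $B_{\rho'}$, and for them the increments of $w-\Psi$ and of $\varphi$ have a nonnegative product. So the term with the double integral is at least
\[
 \int\varphi(x)\int a(x,y)(\Psi(x)-\Psi(y))K_r(x-y)\,dy\,dx\ge-C_1\frac{r^\vartheta}dS(\rho')\int\varphi .
\]
Where $\varphi>0$ we have $b_rw\ge c_0\mu\beta$. Hence $\varphi=0$ as soon as $c_0\beta>C_1r^\vartheta d^{-1}S(\rho')+r^{-A}\lambda$. Arguing in the same way for $-w$, we obtain
\[
 S(\rho)\le Cr^\vartheta d^{-1}S(\rho')+Cr^{-A}\lambda .
\]
Choose $r=c\,d^{\max\{1,1/\vartheta\}}$ with $c$ small. Then $S(\rho)\le\frac12S(\rho')+Cd^{-A'}\lambda$ for some $A'$, and the standard iteration lemma \cite[Lemma 6.1]{Gi} finishes the proof.
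\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:poly}(i)]
We verify \eqref{eq:H} with $\gamma=1$. Let $u$ be normalized with $\omega(u;B_1)\ge\delta$. Constants may now depend on $\delta$.

For each $t\in\R$ there is a point of $B_1$ at which $|u-t|\ge\delta$. By Lemma~\ref{la:holder}, $|u-t|\ge\delta/2$ on a ball of radius $2r_0$ around this point, where $r_0=r_0(\delta)\le1$. For $r\le r_0$ and $x\in B_{14}$, at least half of this ball lies outside $B_r(x)$. Hence $\partial_tF_r(x,t)\ge c$. Combining this with Lemma~\ref{la:F}(c), we find
\begin{equation}\label{eq:coercive}
 \partial_tF_r(x,t)\ge c_0\mu\qquad(x\in B_{14},\ |t|\le M,\ r\le r_0).
\end{equation}

Let $0<|h|\le\frac12$ and $w=u(\cdot+h)-u$, and put $u_t=u+tw$ for $t\in[0,1]$. Subtract \eqref{eq:split} from its translate by $h$. The result is the equation of Lemma~\ref{la:max} in $B_9$, with
\begin{equation}\label{eq:coeff}
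\begin{split}
 a(x,y)&=\int_0^1J'(u_t(x)-u_t(y))\,dt,\\
 b_r(x)&=\int_0^1(\partial_tF_r)(x+th,u_t(x))\,dt,\\
 g_r(x)&=-\int_0^1h\cdot(\nabla_xF_r)(x+th,u_t(x))\,dt .
\end{split}
\end{equation}
By \eqref{eq:coercive} and Lemma~\ref{la:F}(a), $b_r\ge c_0\mu$ and $|g_r|\le C\mu r^{-A}|h|$. By Lemma~\ref{la:holder}, $a(x,y)\le C|x-y|^{\gamma_0(p-2)}$ for any $\gamma_0<\frac{sp}{p-1}$. So we may take $\vartheta=\gamma_0(p-2)+1-sp$. This number is positive for $\gamma_0$ close to $\frac{sp}{p-1}$, because its limit is $1-\frac{sp}{p-1}>0$. Lemma~\ref{la:max} gives $|w|\le C|h|$ in $B_8$, which proves \eqref{eq:H}.
\end{proof}

\section{The full range of differentiability: Proof of Theorem~\ref{th:diff}}\label{s:diff}

Put $\sigma=s+\eps$, so that $\sigma(p-1)=\tau+sp$, and fix $\gamma\in(\sigma,1)$. Let $k\ge0$ be the smallest integer with $sp+k\ge p-1$. Then $\kappa\ge1$ and $-s<\tau<k$. If $v$ is a solution in a ball $B$ whose right-hand side is a polynomial of degree less than $k$, then
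\begin{equation}\label{eq:decay}
 \omega(v;2^{-N}B)\le C2^{-N\gamma}E_k(v;B)\qquad(N\ge1).
\end{equation}
This follows from Theorem~\ref{th:poly}(i) if $sp<p-1$, and from Lemma~\ref{la:holder} with $k=0$ otherwise.

By scaling we may assume that the ball in Theorem~\ref{th:diff} is $B_{1/4}$, and that $E_0(u;B_4)\le1$ and $\|f\|_{B^\tau_{\ell,\ell}}\le1$. We write the proof for $q<\infty$. For $q=\infty$, the sums and integrals of $q$-th and $\ell$-th powers are replaced by suprema.

\medskip\noindent\emph{Step 1: Polynomial approximation of the data.}
Let $f=\sum_{j\ge0}f_j$ be the inhomogeneous Littlewood--Paley decomposition \cite{Tr}, and let $\beta_j=2^{j\tau}\|f_j\|_{\ell}$. Then $\sum_j\beta_j^\ell\le C$. For $j\ge1$ write $f_j=\operatorname{div}G_j$ with $G_j=\nabla\Delta^{-1}f_j$. Both $\nabla^kf_j$ and $G_j$ are convolutions of $f_j$ with rescaled Schwartz functions. Hence the functions
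\[
 f_j^\ast(x):=2^{-jk}\sup_{B_{2^{-j}}(x)}|\nabla^kf_j|,\qquad \tilde f_j:=|f_j|+2^j|G_j|
\]
have $L^\ell$ norm at most $C\|f_j\|_\ell$. For $i\ge0$ define $d_i\ge0$ by
\[
 d_i(x)^{p-1}:=2^{-isp}\bigg(\sum_{j\le i}2^{(j-i)k}f_j^\ast(x)+\sum_{j>i}2^{(i-j)s}\Big(\fint_{B_{2^{1-i}}(x)}\tilde f_j^{\,p'}\Big)^{\frac1{p'}}\bigg).
\]
Since $\ell\ge p'$, Jensen's inequality gives
\[
 2^{i\sigma(p-1)}\|d_i^{\,p-1}\|_\ell\le C\sum_{j\le i}2^{-(i-j)(k-\tau)}\beta_j+C\sum_{j>i}2^{-(j-i)(s+\tau)}\beta_j .
\]
As $-s<\tau<k$, Young's inequality for sequences implies
\begin{equation}\label{eq:d}
 \sum_{i\ge0}2^{i\sigma q}\|d_i\|_q^q\le C .
\end{equation}

Let $r=2^{-i}$, and let $P_{x,i}$ be the Taylor polynomial of $\sum_{j\le i}f_j$ at $x$ of degree $k-1$. We claim that
\begin{equation}\label{eq:fP}
 |(f-P_{x,i})[\varphi]|\le Cr^{\frac n{p'}+s-sp}d_i(x)^{p-1}
\end{equation}
for all $\varphi\in C_c^\infty(B_r(x))$ with $[\varphi]_{W^{s,p}(\R^n)}\le1$. For $j\le i$, the Taylor remainder of $f_j$ in $B_r(x)$ is at most $C2^{(j-i)k}f_j^\ast(x)$, while $\|\varphi\|_1\le Cr^{n/p'+s}$ by Poincar\'e's inequality. For $j>i$, let $\varphi_j$ be a mollification of $\varphi$ at scale $2^{-j}$. It is supported in $B_{2r}(x)$, and $\|\varphi-\varphi_j\|_p+2^{-j}\|\nabla\varphi_j\|_p\le C2^{-js}$. Therefore
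\[
 |f_j[\varphi]|=\Big|\int f_j(\varphi-\varphi_j)-\int G_j\cdot\nabla\varphi_j\Big|\le C2^{-js}\|\tilde f_j\|_{L^{p'}(B_{2r}(x))}.
\]
Summing over $j$ proves \eqref{eq:fP}.

\medskip\noindent\emph{Step 2: Comparison.}
Fix $x\in B_1$ and write $\omega_i(x)=\omega(u;B_{2^{-i}}(x))$. Lemma~\ref{la:comp} provides a solution $v$ of $\pl{D}v=P_{x,i}$ in $B=B_{2^{-i}}(x)$ with $v=u$ outside $B$. By that lemma, \eqref{eq:fP} and Poincar\'e's inequality,
\[
 \Big(\fint_B|u-v|^p\Big)^{\frac1p}\le Cd_i(x),\qquad\text{so}\qquad E_k(v;B)\le E_k(u;B)+Cd_i(x).
\]
We apply \eqref{eq:decay} to $v$, and Lemma~\ref{la:tail} to $u$. Since $\kappa\ge1$ and $E_k(u;B_1(x))\le C$, we obtain
\[
 \omega_{i+N}(x)\le C2^{-N\gamma}\Big(\sum_{j=0}^i2^{j-i}\omega_j(x)+2^{-i}\Big)+C_Nd_i(x).
\]
For $y_i=2^{i\sigma}\omega_i(x)$ this reads
\[
 y_{i+N}\le C2^{-N(\gamma-\sigma)}\Big(\sum_{j=0}^i2^{-(i-j)(1-\sigma)}y_j+2^{-i(1-\sigma)}\Big)+C_N2^{i\sigma}d_i(x).
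\]
Also $y_i\le C_N$ for $i<N$. Take the $q$-norm over $0\le i\le I$, and fix $N$ so large that the sum over $j$ can be absorbed. Letting $I\to\infty$ gives
\[
 \sum_{i\geq 0}2^{i\sigma q}\omega_i(x)^q\le C+C\sum_{i\geq 0}2^{i\sigma q}d_i(x)^q .
\]
We integrate over $B_1$ and use \eqref{eq:d} to get $\sum_i2^{i\sigma q}\|\omega_i\|_{L^q(B_1)}^q\le C$.

\medskip\noindent\emph{Step 3: Conclusion.}
Let $x,y\in B_{1/4}$ be Lebesgue points with $2^{-i-2}\le|x-y|<2^{-i-1}$. Telescoping the mean values gives $|u(x)-u(y)|\le C\sum_{j\ge i}(\omega_j(x)+\omega_j(y))$. Hence, by Young's inequality again,
\[
 [u]^q_{W^{\sigma,q}(B_{1/4})}\le C\sum_{i\ge0}2^{i\sigma q}\Big(\sum_{j\ge i}\|\omega_j\|_{L^q(B_1)}\Big)^q\le C .
\]
A covering argument gives $u\in W^{\sigma,q}_{loc}(\Omega)$. \qed

\section{Regularity of the gradient: Proof of Theorems~\ref{th:poly}(ii) and~\ref{th:reg}}\label{s:high}

In this section $sp\le p-2$. In particular $p>2$, and $J'$ is locally H\"older continuous with exponent $\theta:=\min\{1,p-2\}$. By Theorem~\ref{th:poly}(i), a normalized $u$ has Lipschitz constant at most $C$ in $B_8$. So \eqref{eq:split} holds pointwise, with an absolutely convergent integral:
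\begin{equation}\label{eq:point}
 \int J(u(x)-u(x+z))K_r(z)\,dz+F_r(x,u(x))=0\qquad(x\in B_7).
\end{equation}
We first treat solutions for which $\mu$ is large. Then we show that $\mu$ becomes large after a controlled rescaling.

\begin{lemma}\label{la:C1a}
There is $\mu_0\ge\mu_1$ such that every normalized $u$ with $\mu\ge\mu_0$ satisfies $\|u\|_{C^{1,\theta/2}(B_3)}\le C$.
\end{lemma}

\begin{proof}
Let $\alpha=\theta/2$, $0<|h|\le\frac12$ and $w=(u(\cdot+h)-u)/|h|$. Then $|w|\le C$ in $B_7$. Let $a$, $b_1$, $g_1$ be the coefficients \eqref{eq:coeff} of the increment $u(\cdot+h)-u$. By Lemma~\ref{la:F}, $b_1\ge c\mu$, and the functions $b_1$ and $g_1/|h|$ have $C^{0,\theta}(B_6)$ norm at most $C\mu$. From \eqref{eq:point} we get
\[
 w(x)+\int H(x,y)(w(x)-w(y))\,dy=g(x)\qquad(x\in B_5),
\]
where $H(x,y)=a(x,y)K_1(x-y)/b_1(x)$ and $g=g_1/(|h|b_1)$, so that $\|g\|_{C^{0,\theta}(B_5)}\le C$.

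Let $x,x'\in B_5$ and $d=|x-x'|$. Since $u$ is Lipschitz, $a(x,y)\le C|x-y|^{p-2}$, and $|a(x,y)-a(x',y)|\le Cd^\theta|x-y|^{p-2-\theta}$ if $2d\le|x-y|<2$. Using $sp\le p-2$, we conclude that
\begin{equation}\label{eq:Hker}
\begin{split}
 0\le H(x,y)&\le C\mu^{-1}|x-y|^{-n},\\
 |H(x,y)-H(x',y)|&\le C\mu^{-1}d^\theta|x-y|^{-n-\theta}\qquad\text{if }|x-y|\ge2d .
\end{split}
\end{equation}
Moreover $H(x,y)=0$ for $|x-y|\ge1$.

Take $\eta\in C_c^\infty(B_4)$ with $\eta=1$ on $B_3$, and put $W=\eta w$. For $x\in B_5$,
\[
 W(x)+\int H(x,y)(W(x)-W(y))\,dy=G(x),
\]
where
\[
 G(x):=\eta(x)g(x)+\int H(x,y)(\eta(x)-\eta(y))w(y)\,dy .
\]
Splitting the last integral at $|x-y|=2d$ and using \eqref{eq:Hker}, we find $|G(x)-G(x')|\le Cd^\theta\log(2+1/d)\le Cd^\alpha$.

The seminorm $[W]:=[W]_{C^{0,\alpha}(\R^n)}=[W]_{C^{0,\alpha}(B_5)}$ is finite, because $W$ is Lipschitz for each fixed $h$. We subtract the equations at $x$ and $x'$. The integrals over $|x-y|<2d$ are at most $C\mu^{-1}[W]d^\alpha$. The difference of the remaining integrals equals
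\begin{multline*}
 (W(x)-W(x'))\int_{|x-y|\ge2d}H(x,y)\,dy\\
 +\int_{|x-y|\ge2d}(H(x,y)-H(x',y))(W(x')-W(y))\,dy .
\end{multline*}
The first term has the sign of $W(x)-W(x')$. The second is at most $C\mu^{-1}[W]d^\alpha$ in absolute value, since $\alpha<\theta$. Hence $[W]\le C+C\mu^{-1}[W]$. For large $\mu$ this gives $[W]\le C$ uniformly in $h$, and the lemma follows as $h\to0$.
\end{proof}

\begin{lemma}\label{la:boot}
Let $u$ be normalized with $\mu\ge\mu_1$. Let $m\ge1$ be an integer, $\alpha\in(0,1]$ and $0<\rho'<\rho\le3$, and suppose that $\|u\|_{C^{m,\alpha}(B_\rho)}\le C_0$. Put $\nu=\theta\alpha^2/2$, and let $m+\alpha<\gamma\le m+\alpha+\nu$, where $\gamma\le p-1$ unless $p$ is an even integer. Then $\|u\|_{\Lip_\gamma(B_{\rho'})}\le C$.
\end{lemma}

\begin{proof}
Let $N=\lceil\gamma\rceil\geq m+1$ and $\Delta_h^N\phi(x)=\sum_{i=0}^N(-1)^{N-i}\binom Ni\phi(x+ih)$. Fix $\rho'<\rho_0<\rho_1<\rho$, and let $N|h|<\min\{1,\rho-\rho_1\}$. We apply $\Delta_h^N$ to \eqref{eq:point} at a point $x\in B_{\rho_1-r}$ and derive a linear equation for $w=\Delta_h^Nu$.

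\medskip\noindent\emph{Step 1: The short-range term.}
For $0<|z|<r$ let $V=(u-u(\cdot+z))/|z|$ and $\lambda=|z|^{(\alpha-1)/m}\ge1$. Then
\[
 |\nabla^jV|\le C\quad(j<m),\qquad|\nabla^mV|\le C\lambda^m,\qquad[\nabla^mV]_{C^{0,\alpha}}\le C/|z| .
\]
We claim that $\mathcal R:=\Delta_h^N[J(V)](x)-J'(V(x))\Delta_h^NV(x)$ satisfies
\begin{equation}\label{eq:R}
 |\mathcal R|\le C|h|^\gamma|z|^{\nu-1}.
\end{equation}
Since $2\nu\le\alpha^2$, we have $(1-\alpha)\frac\gamma m\le(1-\alpha)(1+\alpha+\nu)\le1-\nu$. Thus $\lambda^\gamma\le|z|^{\nu-1}$. If $\lambda|h|\ge1$, then \eqref{eq:R} follows from $|\mathcal R|\le C\le C(\lambda|h|)^\gamma$.

Suppose that $\lambda|h|<1$. Let $T(t)$ be the Taylor polynomial of degree $m$ of $t\mapsto V(x+th)$ at $t=0$. It is a polynomial in $\lambda|h|t$ with bounded coefficients. Since $J$ is locally of class $\Lip_\gamma$, it follows that
\[
 |\Delta_1^N[J(T)](0)|\le C(\lambda|h|)^\gamma\le C|h|^\gamma|z|^{\nu-1}.
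\]
For $0\le i\le N$, the remainders $e_i=V(x+ih)-T(i)$ satisfy
\[
 |e_i|\le C|h|^m|z|^{-1}\min\{|z|,|h|\}^\alpha,\qquad|T(i)-V(x)|+|e_i|\le C\lambda|h| .
\]
With $\theta'=\theta\alpha\le\theta$ we therefore have
\[
 J(V(x+ih))=J(T(i))+J'(V(x))e_i+O\big(|e_i|(\lambda|h|)^{\theta'}\big).
\]
Because $\Delta_1^NT=0$, the $N$-th difference of the sequence $(e_i)$ is $\Delta_h^NV(x)$. It remains to estimate the error term. Put $\beta=(1-\frac\alpha2)\theta'\le\alpha$. Using $\min\{|z|,|h|\}^\alpha\le|z|^\beta|h|^{\alpha-\beta}$ and $\lambda\le|z|^{\alpha-1}$, we get
\[
 |e_i|(\lambda|h|)^{\theta'}\le C|h|^{m+\alpha+\theta'-\beta}|z|^{-1+\beta-(1-\alpha)\theta'}=C|h|^{m+\alpha+\nu}|z|^{\nu-1}.
\]
This proves \eqref{eq:R}.

Multiply \eqref{eq:R} by $|z|^{p-1}K_r(z)$ and integrate. The function $|z|^{p-2-sp+\nu-n}$ is integrable on $B_1$. So the $N$-th difference of the first term of \eqref{eq:point} equals
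\[
 \int J'(u(x)-u(y))(w(x)-w(y))K_r(x-y)\,dy+O(|h|^\gamma).
\]

\medskip\noindent\emph{Step 2: The long-range term.}
Now let $T$ be the Taylor polynomial of degree $m$ of $t\mapsto u(x+th)$, and let $e_i=u(x+ih)-T(i)=O(|h|^{m+\alpha})$. By Lemma~\ref{la:F}(a), $F_r(x+ih,u(x+ih))$ equals
\[
 F_r(x+ih,T(i))+\partial_tF_r(x,u(x))\,e_i+O(\mu r^{-A}|h|^{m+\alpha+\theta}),
\]
and the $N$-th difference in $i$ of the first term is $O(\mu r^{-A}|h|^\gamma)$. Hence
\[
 \Delta_h^N[F_r(\cdot,u)](x)=\partial_tF_r(x,u(x))\,w(x)+O(\mu r^{-A}|h|^\gamma).
\]

\medskip\noindent\emph{Step 3: Conclusion.}
By Steps 1 and 2, $w$ satisfies the hypotheses of Lemma~\ref{la:max} with $a(x,y)=J'(u(x)-u(y))$, $\vartheta=1$ and $b_r=\partial_tF_r(\cdot,u)\ge c\mu$, and with $|g_r|\le C\mu r^{-A}|h|^\gamma$. So $|\Delta_h^Nu|\le C|h|^\gamma$ in $B_{\rho_0}$, and Lemma~\ref{la:camp}(b) applies.
\end{proof}

The gain $\nu$ in Lemma~\ref{la:boot} is positive and increases with $\alpha$. Starting from Lemma~\ref{la:C1a}, we therefore reach any $\gamma$ allowed in Theorem~\ref{th:poly}(ii) in finitely many steps. Thus
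\begin{equation}\label{eq:largemu}
 u\text{ normalized},\quad\mu(u)\ge\mu_0\quad\Longrightarrow\quad[u]_{\Lip_\gamma(B_1)}\le C .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:poly}(ii)]
We may assume that $\kappa>\gamma$, and we verify \eqref{eq:H}. Let $u$ be normalized with $\omega(u;B_1)\ge\delta$, and put $v=u-u(0)$. Then $|v(y)|\le C|y|$ in $B_1$. For $0<t\le1$ define
\[
 e(t):=\frac{E_k(v,0;B_t)}t>0,\qquad Q(t):=\int_{t<|y|<1}\Big(\frac{|v(y)|}{|y|}\Big)^{p-2}\frac{dy}{|y|^n}.
\]
The function $v_t(x)=v(tx/16)/(te(t))$ is normalized. Since $sp\le p-2$, we have $t^{sp-p+2}\ge|y|^{sp-p+2}$ for $|y|\ge t$. Hence
\begin{equation}\label{eq:mut}
 \mu(v_t)\ge\frac{(t/16)^{sp}}{(te(t))^{p-2}}\int_{t<|y|<1}|v|^{p-2}K(y)\,dy\ge16^{-sp}\frac{Q(t)}{e(t)^{p-2}} .
\end{equation}

Write $e=e_1+e_2$, where
\[
 e_1(t)^p=t^{-p}\fint_{B_t}|v|^p,\qquad e_2(t)^{p-1}=t^{sp+k-p+1}\int_{D\setminus B_t}\frac{|v|^{p-1}}{|y|^{n+sp+k}}\,dy .
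\]
We have $sp+k>p-1$, and the part of the last integral over $D\setminus B_1$ is bounded. So $e(t)\le C$. By Fubini's theorem and $|v(y)|\le C|y|$,
\begin{equation}\label{eq:fub}
 \int_\rho^1e(t)^p\,\frac{dt}t\le C\int_\rho^1\big(e_1(t)^p+e_2(t)^{p-1}\big)\frac{dt}t\le C+CQ(\rho).
\end{equation}
Moreover $\delta^p\le\fint_{B_1}|v|^p\le Ct^{n+p}+CQ(t)$. So there is $t_0=t_0(\delta)$ such that $Q(t)\ge c\delta^p$ for $t\le t_0$.

Suppose that $\mu(v_t)<\mu_0$ for all $t\in[\rho,t_0]$. Then \eqref{eq:mut} gives $Q(t)\le Ce(t)^{p-2}$ on this interval. Consequently $e(t)\ge c(\delta)>0$ there, and $Q(\rho)\le C$. By \eqref{eq:fub}, $\log(t_0/\rho)\le C(\delta)$.

It follows that there is $t_\ast(\delta)>0$ such that $\mu(v_t)\ge\mu_0$ for some $t\in[t_\ast,t_0]$. Applying \eqref{eq:largemu} to $v_t$ gives $[u]_{\Lip_\gamma(B_{t_\ast/16})}\le Ct_\ast^{1-\gamma}$. This is \eqref{eq:H}, and Lemma~\ref{la:stop} completes the proof.
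\end{proof}

Theorem~\ref{th:reg} is the case $k=0$ of Theorem~\ref{th:poly}.

\section{Optimality: Proof of Theorem~\ref{th:sharp}}\label{s:sharp}

Choose a measurable $g:\R^n\to[-1,1]$ which vanishes in $B_3$, is odd in $x_1$, is nonnegative for $x_1>0$, and takes each rational value in $[-1,1]$ on a set of positive measure. By Lemma~\ref{la:comp} there is a unique solution of $\pl{\R^n}u=0$ in $B_1$ with $u-g\in W_0^{s,p}(B_1)$. It is odd in $x_1$ by uniqueness. Testing with $(\pm u-1)_+$ shows that $|u|\le1$. By Theorem~\ref{th:reg}, $u\in C^1(B_1)$.

The function $u$ is not constant in $B_1$. Otherwise $u=g$, whereas by reflection $\int J(g(y))K(x-y)\,dy>0$ for $x\in B_1$ with $x_1>0$. Hence there is $x_0\in B_1$ such that $\nabla u(x_0)\ne0$ and $u(x_0)$ is rational. The set $Z=\{y:u(y)=u(x_0)\}$ has positive measure outside $B_1$.

Suppose that $u\in\Lip_{p-1+\nu}(B_{4r}(x_0))$ for some $\nu,r>0$. Decreasing these numbers, we may assume that $(p-1,p-1+\nu]$ contains no integer, that $B_{4r}(x_0)\Subset B_1$, and that $\nabla u\ne0$ in this ball. Then $|Z\cap B_{4r}(x_0)|=0$.

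Let $N=\lceil p\rceil$. There is $t_0\in\R$ with $c_\ast:=\Delta_1^NJ(t_0)\ne0$. Indeed, otherwise $\Delta_h^NJ\equiv0$ for all $h>0$ by homogeneity, and $J$ would be a polynomial. With $e=\nabla u(x_0)/|\nabla u(x_0)|$, define
\[
 \mathcal D_h\phi:=h^{1-p}\sum_{i=0}^N(-1)^{N-i}\binom Ni\phi\big(x_0+(t_0+i)he\big),\qquad h>0 .
\]
For small $h$ we have $|\mathcal D_h\phi|\le C[\phi]_{\Lip_{p-1}(B_r(x_0))}$. If $\phi$ is of class $\Lip_{p-1+\nu}$ near $x_0$, then $\mathcal D_h\phi\to0$ as $h\to0$. We apply $\mathcal D_h$ to the pointwise equation
\[
 \int J(u(x)-u(x+z))K_r(z)\,dz+\int J(u(x)-u(y))K^r(x-y)\,dy=0 .
\]

Consider the first integral. The function $V=(u-u(\cdot+z))/|z|$ is bounded, and its $\Lip_{p-1}(B_r(x_0))$ norm is at most $C|z|^{\nu-1}$. By interpolation, $V$ has bounded $\Lip_{p-1}$ norm after rescaling to the length $|z|^{(1-\nu)/(p-1)}$. Hence $[J(V)]_{\Lip_{p-1}(B_r(x_0))}\le C|z|^{\nu-1}$. So $\mathcal D_h$ of the integrand is dominated by the integrable function $C|z|^{p-2+\nu}K_r(z)$. For almost every $z\in B_r$ we have $x_0+z\notin Z$, and then the integrand is of class $\Lip_{p-1+\nu}$ near $x_0$. The contribution of the first integral therefore tends to zero.

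In the second integral, $\mathcal D_h$ of the integrand is dominated by $C(1+|y|)^{-n-sp}$. It tends to zero if $y\notin Z$. If $y\in Z$, it tends to $c_\ast|\nabla u(x_0)|^{p-1}K^r(x_0-y)$, by the homogeneity of $J$. Dominated convergence gives
\[
 c_\ast|\nabla u(x_0)|^{p-1}\int_ZK^r(x_0-y)\,dy=0,
\]
which is a contradiction. \qed

\appendix
\section{Tools}

The next statement consists of special cases of the theorems of Di Castro, Kuusi and Palatucci \cite[Theorem 1.1]{DKP} and of Brasco, Lindgren and Schikorra \cite[Theorem 1.4]{BLS}. We have bounded the tails by H\"older's inequality, and in (b) we have used a covering argument.

\begin{theorem}\label{th:known}
Let $v\in W^{s,p}(\R^n)$.
\begin{enumerate}
\item[(a)] Let $\tilde K$ be an even measurable kernel with $\Lambda^{-1}K\le\tilde K\le\Lambda K$. Suppose that $v\ge0$ and
\[
 \iint J(v(x)-v(y))(\varphi(x)-\varphi(y))\tilde K(x-y)\,dx\,dy\le0
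\]
for all $0\le\varphi\in C_c^\infty(B_1)$. Then $\|v\|_{L^\infty(B_{1/2})}\le C(n,s,p,\Lambda)\|v\|_{L^p(\R^n)}$.
\item[(b)] Suppose that $\pl{\R^n}v=g$ in $B_1$, with $v,g\in L^\infty(B_1)$. Then for $0<\gamma<\min\{1,\frac{sp}{p-1}\}$,
\[
 [v]_{C^{0,\gamma}(B_{1/2})}\le C(n,s,p,\gamma)\Big(\|v\|_{L^\infty(B_1)}+\|v\|_{L^p(\R^n)}+\|g\|_{L^\infty(B_1)}^{\frac1{p-1}}\Big).
\]
\end{enumerate}
\end{theorem}

We also use two classical characterizations of $\Lip_\gamma$. The first is Campanato's theorem \cite{Ca}. The second is the characterization by finite differences, see \cite{Tr} for $\gamma\notin\mathbb N$. For $\gamma\in\mathbb N$ it follows by letting $h\to0$, which bounds all directional derivatives of order $\gamma$.

\begin{lemma}\label{la:camp}
Let $\gamma>0$.
\begin{enumerate}
\item[(a)] Suppose that $\omega(u;B_1)\le1$, and that
\[
 \inf_{\deg T<\gamma}\Big(\fint_{B_\rho(x)}|u-T|^p\Big)^{1/p}\le\rho^\gamma
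\]
for all $x\in B_{1/2}$ and $\rho\le\frac12$. Then $[u]_{\Lip_\gamma(B_{1/2})}\le C$.
\item[(b)] Suppose that $|u|\le1$ in $B_{\rho+\lceil\gamma\rceil h_0}$, and that $|\Delta_h^{\lceil\gamma\rceil}u|\le|h|^\gamma$ in $B_\rho$ for all $|h|<h_0$. Then $\|u\|_{\Lip_\gamma(B_{\rho'})}\le C(n,\gamma,\rho,\rho',h_0)$ for $\rho'<\rho$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{la:tail}
Let $B\subset D$ be a ball. If $B'\subset B$ is a ball with at least a quarter of its radius, then $E_k(u;B')\le CE_k(u;B)$. Moreover, for $j\ge0$,
\[
 E_k(u;2^{-j}B)\le C\sum_{i=0}^j2^{-(j-i)\kappa}\omega(u;2^{-i}B)+C2^{-j\kappa}E_k(u;B).
\]
\end{lemma}

\begin{proof}
The first claim holds because, outside $B$, the distances to the two centers are comparable. For the second, let $\omega_i=\omega(u;2^{-i}B)$ and let $c_i$ be the mean of $u$ over $2^{-i}B$. Then $|c_{i+1}-c_i|\le C\omega_i$. We estimate $E_k(u,c_j;2^{-j}B)$ by Minkowski's inequality. The ball $2^{-j}B$ contributes at most $C\omega_j$. For $i<j$, the annulus $2^{-i}B\setminus2^{-i-1}B$ contributes at most $C2^{-(j-i)\kappa}\sum_{l=i}^j\omega_l$. The set $D\setminus B$ contributes at most $C2^{-j\kappa}(E_k(u;B)+\sum_{l=0}^j\omega_l)$. We conclude by exchanging the order of summation.
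\end{proof}

Finally, let $W_0^{s,p}(B)$ be the closure of $C_c^\infty(B)$ in $W^{s,p}(\R^n)$, normed by $[\,\cdot\,]_{W^{s,p}(\R^n)}$.

\begin{lemma}\label{la:comp}
Let $u\in W^{s,p}_{loc}(\Omega)$ satisfy $\int_D|u|^{p-1}(1+|y|)^{-n-sp}dy<\infty$. Let $B$ be a ball with $2B\Subset\Omega$, and let $P$ be a polynomial. There is a unique $\phi\in W^{s,p}_0(B)$ such that $v=u+\phi$ solves $\pl{D}v=P$ in $B$, and
\[
 [\phi]_{W^{s,p}(\R^n)}^{p-1}\le C(n,s,p)\,\|\pl{D}u-P\|_{(W_0^{s,p}(B))^\ast}.
\]
\end{lemma}

\begin{proof}
The map $\mathcal L\phi=\pl{D}(u+\phi)$ is continuous from $W_0^{s,p}(B)$ to its dual. This follows from H\"older's inequality on $2B\times2B$, and from the tail condition on $B\times(D\setminus2B)$. By \eqref{eq:J},
\[
 (\mathcal L\phi_1-\mathcal L\phi_2)[\phi_1-\phi_2]\ge c[\phi_1-\phi_2]^p_{W^{s,p}(2B)}\ge c[\phi_1-\phi_2]^p_{W^{s,p}(\R^n)} .
\]
The last inequality holds because, for $x\in B$, the integral of $K(x-y)$ over $y\in 2B\setminus B$ dominates a fixed multiple of the integral over $\R^n\setminus2B$. The Browder--Minty theorem gives existence and uniqueness. Taking $\phi_1=\phi$ and $\phi_2=0$ gives the estimate.
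\end{proof}

\end{document}
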